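\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{lem}{Lemma}
\newtheorem{ther}{Theorem}
\newtheorem{deft}{Definition}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Explicit Lattices Attaining Zador's Bound\\ and the Gaussian Dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time construction of $n$-dimensional lattices that perform as well as random codebooks. Their normalized second moment is at most Zador's random-coding bound times $1+n^{-3/2+o(1)}$. Lattices of this quality were previously obtained only by averaging over random ensembles. On the Gaussian channel without power constraint, the same lattices attain the optimal dispersion and third-order term. A nested pair attains the optimal second-order rate for the Gaussian Gelfand-Pinsker problem, and in particular for the power-constrained Gaussian channel. The closest lattice point can be found exactly in time $\exp(O(\sqrt{n\log n}))$, and we show that every lattice with a comparable second moment needs $\exp(\Omega(\sqrt n))$ trellis states. The construction concatenates lattices of logarithmic dimension with a tail-biting code built from Reed-Solomon codes.
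\end{abstract}

\section{Introduction}
The loss of a lattice quantizer $L\subset\R^n$ is measured by its normalized second moment (NSM) $G(L)$. With dithering and entropy coding, $L$ compresses a Gaussian source within $\frac12\log(2\pi eG(L))$ nats per sample of the rate-distortion bound \cite{ZFfilter}. Let $\omega_n$ be the volume of the unit ball and $\gamma$ be Euler's constant. No quantizer beats the sphere bound $G_S(n)$, and a Poisson random codebook attains Zador's bound $G_Z(n)$ \cite{Zador}, where
\begin{align}
G_S(n)&=\frac{1}{(n+2)\omega_n^{2/n}}=\frac1{2\pi e}\Big(1+\frac{\log(\pi n)-2}{n}+O\Big(\frac{\log^2n}{n^2}\Big)\Big),\\
G_Z(n)&=\frac{\Gamma(1+2/n)}{n\,\omega_n^{2/n}}=\frac1{2\pi e}\Big(1+\frac{\log(\pi n)-2\gamma}{n}+O\Big(\frac{\log^2n}{n^2}\Big)\Big).\label{eq:zador}
\end{align}
Ordentlich recently proved that random lattices attain $G_Z(n)$ up to an exponentially small error \cite{Ord}. Random lattices also attain the optimal dispersion of the unconstrained Gaussian channel \cite{IZF}. These proofs do not identify a particular lattice.

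Polar lattices are explicit. Liu, Shi and Ling showed that they achieve the Gaussian rate-distortion bound and solve the Gaussian Wyner-Ziv and Gelfand-Pinsker problems \cite{LSL}, and their NSM tends to $1/(2\pi e)$ \cite{LLLB}. These statements concern the limit $n\to\infty$. They leave open whether an explicit lattice can match a random one at the same dimension.

In this work, we show that it can. The construction is a concatenation. Concatenation usually has a large loss, because an inner code of length $O(\log n)$ is far from the Shannon limit. We avoid the loss by asking something else of the inner lattice. The difference of two independent quantization errors has twice the variance of one error. Apart from a peak at the origin, it can therefore be spread evenly over the cosets of an inner lattice that is too sparse to smooth a single error. This property can be enforced by a search in dimension $O(\log n)$. Once it holds, all outer codewords contribute equally to the main part of the theta series of the concatenated lattice. A sum that is normally estimated by averaging over random codes can then be evaluated for a fixed code. This determines the statistics of pairs of lattice points near a random target, and Slepian's inequality converts those into a bound on the distance to the nearest point.

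\subsection{Contributions}
For every sufficiently large $n$, we construct lattices in deterministic polynomial time with the following properties.
\begin{itemize}
\item Balls of any given radius around the lattice points cover as much of space as balls around a Poisson process of density smaller by a factor $1-n^{-1/2+o(1)}$, up to an additive $n^{-10}$ (Theorem~\ref{thm:main}). Hence the NSM satisfies $G(L)\le G_Z(n)(1+n^{-3/2+o(1)})$ (Theorem~\ref{thm:nsm}). This matches Zador's bound through the $1/n$ term of \eqref{eq:zador}.
\item On the unconstrained Gaussian channel, the error probability exceeds that of a Poisson constellation by at most $n^{-1+o(1)}$, so the density is optimal up to a constant factor (Theorem~\ref{thm:awgn}). A nested pair achieves the optimal second-order rate for Gelfand-Pinsker coding with arbitrary interference (Theorem~\ref{thm:gp}).
\item Exact nearest-neighbor quantization takes time $\exp(O(\sqrt{n\log n}))$. For trellis algorithms, the exponent is optimal up to the factor $\sqrt{\log n}$ (Proposition~\ref{prop:trellis}).
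\end{itemize}

\subsection{Relation to Prior Works}
The existence of quantization-good lattices was first deduced from Rogers' covering theorem \cite{ZFnoise}. The sharpest existence result is \cite{Ord}. That paper also shows that $G_Z(n)$ agrees, up to $O(n^{-2}\log^2n)$, with the lower bound conjectured by Conway and Sloane for all quantizers \cite{CS85}. Low-density Construction-A lattices are quantization-good as a random ensemble \cite{VK}, and Kudryashov and Yurkov found good lattice quantizers by searching over tail-biting convolutional codes \cite{KY}.

The redundancy bounds known for polar codes in lossy compression are small powers of $1/n$ \cite{GB}. In channel coding, large kernels give a gap to capacity of $n^{-1/2+\epsilon}$ \cite{GRY}. To our knowledge, no explicit lattice family was known to satisfy $2\pi eG(L)-1=o(n^{-1/2})$, or to achieve the dispersion of the Gaussian channel. Polar constructions have much faster encoders and decoders than ours.

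The dispersions of the power-constrained channel, the unconstrained channel and the dirty-paper channel were determined in \cite{PPV}, \cite{IZF} and \cite{Scarlett}, respectively. We use the modulo-lattice scheme of \cite{ESZ}, whose dispersion with random lattices was studied in \cite{JL}.

Several ingredients are classical. Concatenation is due to Forney \cite{Forney}. Thommesen analyzed maximum-likelihood decoding of concatenated codes through the weight distribution of the outer code, with random inner codes \cite{Thom}. Our outer code is a unit-memory code \cite{Lee}. Our condition on the inner lattices is a variant of the flatness factor \cite{LLBS} in which the origin is removed. The perturbation argument in Appendix~\ref{app:main} is suggested by the invariance of exponential Poisson processes under independent displacements (see \cite{RA}).

\subsection{Outline of the Paper}
Section II collects the background. Section III describes the construction and states the main theorem. Sections IV, V and VI apply it to quantization, to the unconstrained Gaussian channel and to Gelfand-Pinsker coding. Section VII lists open problems. The longer proofs are in the appendices.

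\subsection{Notations}
Logarithms are natural unless a base is shown. We write $[N]=\{1,\dots,N\}$ and $y_+=\max(y,0)$. The standard normal distribution function is $\Phi$, and $Q=1-\Phi$. Complex powers are principal values. All asymptotic statements are for sufficiently large $n$.

\section{Background}
\subsection{Lattices and the void probability}
Let $L\subset\R^n$ be a lattice with Voronoi region $\cV(L)$, whose volume is $\det L$. Let $X$ be uniform on $\cV(L)$. Then $G(L)=\E\|X\|^2/(n(\det L)^{2/n})$.

For $v>0$, let $r_L(v)$ be the radius of a ball of volume $v\det L$. The \emph{void probability}
\[
U_L(v)=\Prob\{\|X\|>r_L(v)\}
\]
is the fraction of space not covered by the balls of radius $r_L(v)$ around $L$. It does not change when $L$ is scaled. For a Poisson process, the corresponding fraction is $e^{-v}$. We use the following elementary facts (see also \cite{Ord}).
\begin{itemize}
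\item The ratio $(1-U_L(v))/v$ is the fraction of the ball of radius $r_L(v)$ that lies in $\cV(L)$. It is nonincreasing in $v$, since $\cV(L)$ is convex.
\item Integration of the tail of $\|X\|^2$ gives
\begin{equation}\label{eq:nsm}
G(L)=\frac1{n\omega_n^{2/n}}\int_0^\infty U_L(v)\,d(v^{2/n}).
\end{equation}
\item If $U_L(v)<1/2$, then $U_L(2^nv)=0$ \cite{GMR}. Indeed, the covered set $A$ meets $y-A$ for every $y$, so $y$ is within $2r_L(v)$ of $L$.
\item For every nonnegative or integrable $F$,
\begin{equation}\label{eq:mean}
\E\sum_{x\in X+L}F(x)=\frac1{\det L}\int_{\R^n}F(x)\,dx .
\end{equation}
\end{itemize}

\subsection{Auxiliary results}
We use four known results.
\begin{itemize}
\item Slepian's inequality \cite{Slepian}. Let $(Y_i)$ and $(Y_i')$ be centered Gaussian vectors with equal variances and $\E Y_iY_j\le\E Y_i'Y_j'$ for all $i,j$. Then $\Prob\{Y_i>c_i\ \forall i\}\le\Prob\{Y_i'>c_i\ \forall i\}$ for all real $c_i$.
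\item In a rational lattice of dimension $b$, closest vectors and the Voronoi-relevant vectors can be computed deterministically in time $2^{O(b)}$ times a polynomial in the input length \cite{MV}.
\item For all large $y$, the interval $[y,y+y^{2/3}]$ contains a prime \cite{Ingham}.
\item A chi-square variable with $k$ degrees of freedom satisfies
\begin{equation}\label{eq:chi}
\Prob\{|\chi^2_k-k|\ge y\}\le2\exp\big(-\tfrac18\min(y^2/k,\,y)\big).
\end{equation}
\end{itemize}

\section{Construction of the Lattices}
\subsection{Inner lattices}
Let $\Lambda/\Lambda'$ be a lattice partition of prime order $p$ in $\R^b$. Fix a homomorphism $\lab:\Lambda\to\F_p$ with kernel $\Lambda'$, whose values we call labels.

\begin{deft}\label{def:flat}
The partition $\Lambda/\Lambda'$ is \emph{$\delta$-flat at scale $\sigma$} if, for every $a\in\F_p$ and every complex $\zeta$ with $|\zeta-\frac14|\le\frac1{100}$,
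\[
\Bigg|\det\Lambda'\,\Big(\frac{\zeta}{\pi\sigma^2}\Big)^{b/2}\sum_{\lambda\in\Lambda\setminus\{0\},\ \lab(\lambda)=a}e^{-\zeta\|\lambda\|^2/\sigma^2}-1\Bigg|\le\delta .
\]
\end{deft}
The value $\zeta=\frac14$ corresponds to a Gaussian of variance $2\sigma^2$. It is essential that the origin is excluded, because for the lattices below it would dominate the sum for $a=0$.

\begin{lem}\label{lem:inner}
Fix an integer $k\ge1$ and a real $\sigma_{\max}\ge1$. Let $b$ be sufficiently large, let $p$ be a prime with $b^3\le p\le e^{b/50}$, and let $1\le D\le e^{2b}$. In deterministic time $2^{O(b)}$ one can construct a chain $\Lambda_0/\Lambda_1/\cdots/\Lambda_{k+1}$ of rational lattices in $\R^b$ with the following properties. Each partition has order $p$, and $|\log\det\Lambda_1-\log D|\le e^{-b}$. Moreover, $\Lambda_j/\Lambda_{j+1}$ is $e^{-b/25}$-flat at every scale $\sigma\in[1,\sigma_{\max}]$ for which
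\begin{equation}\label{eq:detcond}
\det\Lambda_{j+1}\le(2\pi e\sigma^2)^{b/2}e^{b/90}.
\end{equation}
\end{lem}
The proof is in Appendix~\ref{app:inner}.

\subsection{Outer code}
Let $m<p$ be even, let $\ell\ge4$, and put $N=\ell m$. Divide $[N]$ into $\ell$ consecutive \emph{sections} of $m$ positions, indexed by $j$ modulo $\ell$. A message consists of $\ell$ polynomials $u_j(y)\in\F_p[y]$ of degree less than $m/2$. Section $j$ of its codeword lists the values of
\[
u_{j+1}(y)+y^{m/2}u_j(y)\qquad\text{at }y=1,\dots,m .
\]
These values determine $u_j$ and $u_{j+1}$. We obtain a linear code $\cC\subset\F_p^N$ of dimension $N/2$, with a tail-biting trellis of $p^{m/2}$ states.

For $A\subseteq[N]$, let $\cC_A$ be the subcode that vanishes outside $A$, and let $a_j$ be the number of positions of $A$ in section $j$. Call section $j$ \emph{high} if $a_j>m/2$ and \emph{low} otherwise. Put $d_j=\min(a_j,m-a_j)$ and $d(A)=\sum_jd_j$. Thus $A$ differs from the union of the high sections in $d(A)$ positions. Let $c(A)$ be the number of $j$ such that section $j$ is high and section $j+1$ is low.

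\begin{lem}\label{lem:outer}
For every $A\subseteq[N]$, we have $\dim\cC_A\le\frac12|A|-\frac1{16}\big(d(A)+m\,c(A)\big)$.
\end{lem}
\begin{IEEEproof}
Write $d=d(A)$ and $c=c(A)$. On $\cC_A$, each of $u_j$ and $u_{j+1}$ ranges over a space of dimension at most $a_j$. If $u_j=0$, then $u_{j+1}$ has $m-a_j$ prescribed roots. So on the subcode of $\cC_A$ where $u_j=0$, the polynomial $u_{j+1}$ ranges over a space of dimension at most
\[
g_j=\min\big((a_j-m/2)_+,\,a_{j+1}\big).
\]
Choose $i$ with $d_i\le d/\ell$. On all of $\cC_A$, the range of $u_{i+1}$ has dimension at most $\min(m/2,a_i,a_{i+1})\le g_i+d_i$. Setting $u_{i+1},u_{i+2},\dots$ to zero in turn gives $\dim\cC_A\le\sum_jg_j+d/4$.

We have $(a_j-m/2)_+=(a_j-d_j)/2$ for every $j$. If $j$ is high and $j+1$ is low, then $g_j$ is smaller than this by $(m/2-d_j-d_{j+1})_+$. The $c$ pairs $\{j,j+1\}$ of this kind are disjoint, so these savings total at least $(mc/2-d)_+\ge\frac18(mc/2-d)$. Hence $\frac12|A|-\dim\cC_A\ge d/4+\frac18(mc/2-d)=d/8+mc/16$.
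\end{IEEEproof}

\subsection{The concatenated lattices}
Fix $0<R_1<R_2$, and let $R\in[R_1,R_2]$ be the desired nesting rate. For a large constant $C_b$, set
\[
b=\lceil C_b\log n\rceil,\quad m=2\big\lceil\sqrt{n/\log n}\,\big\rceil,\quad \ell=\Big\lfloor\frac n{mb}\Big\rfloor,\quad N=\ell m,\quad \beta=\frac nN\in[b,b+1).
\]
Divide the $n$ coordinates into $N$ \emph{blocks}, of dimensions $b_i=\lfloor i\beta\rfloor-\lfloor(i-1)\beta\rfloor\in\{b,b+1\}$. For $A\subseteq[N]$, let $x_A$ be the restriction of $x$ to the blocks in $A$, and let $b_A=\sum_{i\in A}b_i$.

Let $k=\lceil60R\rceil$, and let $p$ be the least prime that is at least $e^{\beta R/k}$. Then
\begin{equation}\label{eq:p}
\theta b\le\log p\le b/50,\qquad\text{where }\theta=\min(R_1,1/120).
\end{equation}
For $C_b$ large we have $e^{\beta R/k}\ge n^3$. The result on prime gaps then gives $\log p\le\beta R/k+1/n$, so $kN\log p=nR+o(1)$.

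Apply Lemma~\ref{lem:inner} in dimensions $b$ and $b+1$, both with $D=(2\pi e)^{\beta/2}p^{1/2}$ and $\sigma_{\max}=2e^{R_2}$. Write $\Lambda_j^{(i)}$ for the chain of dimension $b_i$, and define
\begin{equation}\label{eq:L}
L_j=\big\{(\lambda_1,\dots,\lambda_N):\ \lambda_i\in\Lambda_j^{(i)},\ (\lab\lambda_1,\dots,\lab\lambda_N)\in\cC\big\}.
\end{equation}
The fine lattice is $L_f=L_0$, and the coarse lattice is $L_c=L_k$. They are nested, because $L_k\subset\prod_i\Lambda_1^{(i)}\subset L_0$, and $[L_f:L_c]=p^{kN}$.

We analyze both at once. Let $j\in\{0,k\}$, $\sigma=p^{j/\beta}$ and $L=\sigma^{-1}L_j$. The determinant $D_i$ of $\sigma^{-1}\Lambda_{j+1}^{(i)}$ satisfies
\begin{equation}\label{eq:Di}
D_i=(2\pi e)^{b_i/2}p^{1/2}e^{\eta_i},\qquad \eta_i=(\beta-b_i)\log(\sqrt{2\pi e}\,\sigma)+O(e^{-b}).
\end{equation}
By the choice of the $b_i$, the sum of the $\eta_i$ over any cyclic interval of $[N]$ is $O(1)$, and their total is $o(1)$. In particular \eqref{eq:detcond} holds, so the scaled inner partitions are $e^{-b/25}$-flat at scale $1$. Also
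\begin{equation}\label{eq:det}
\det L=p^{-N/2}\prod_iD_i=(2\pi e)^{n/2}(1+o(1)).
\end{equation}

Let $L^\circ$ be the set of vectors of $L$ whose $N$ blocks are all nonzero. Put $h=(\log p)/32$. Let $\cT$ be the set of $x\in\R^n$ such that $|\|x_i\|^2-b_i|\le h$ for every block $i$, and $|\|x_I\|^2-b_I|\le hm$ for every union $I$ of cyclically consecutive sections. Define the \emph{level} of $x$ as $t(x)=(\|x\|^2-n)/2$. For a constant $K$, put
\[
\cT_0=\{x\in\cT:\ |t(x)|\le K\log n\}.
\]
Finally, let $\cP=X+L$, with $X$ uniform on $\cV(L)$.

\begin{prop}\label{prop:pairs}
For every $K\ge1$, the following hold if $C_b$ is large enough in terms of $K$ and $R_1$.
\begin{enumerate}
\item Uniformly for $|\zeta-\frac14|\le\frac1{100}$,
\[
\sum_{\lambda\in L^\circ}e^{-\zeta\|\lambda\|^2}=\frac{(\pi/\zeta)^{n/2}}{\det L}\big(1+O(n^{-K})\big).
\]
\item A standard Gaussian vector lies outside $\cT$ with probability at most $n^{-K}$.
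\item The expected number of ordered pairs of distinct $x,x'\in\cP\cap\cT_0$ with $x'-x\notin L^\circ$ is at most $n^{-K}$.
\end{enumerate}
\end{prop}
The main term in part 1 is the Gaussian integral that Siegel's mean value formula gives for a random lattice. The proposition is proved in Appendix~\ref{app:pairs}. It leads to our main theorem, which is proved in Appendix~\ref{app:main}.

\begin{ther}\label{thm:main}
Fix $0<R_1<R_2$. Given a sufficiently large $n$ and a rational $R\in[R_1,R_2]$, a deterministic polynomial-time algorithm outputs rational bases of lattices $L_c\subset L_f\subset\R^n$ with $\log[L_f:L_c]=nR+o(1)$. Each $L\in\{L_c,L_f\}$ has the following properties, where $\epsilon_n=O(n^{-1/2}\log^{5/2}n)$.
\begin{enumerate}
\item[(a)] $U_L(v)\le e^{-(1-\epsilon_n)v}+n^{-10}$ for all $v>0$.
\item[(b)] $1-U_L(v)\ge(1-n^{-2})v$ for all $v\le n^{-4}$.
\item[(c)] A point of $L$ closest to a given rational vector can be computed in time $\exp(O(\sqrt{n\log n}))$ times a polynomial in the input length.
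\end{enumerate}
\end{ther}

\section{Quantization}
In this section and the next, ``the constructed lattice'' means $L_f$ for $R=1$.

\begin{ther}\label{thm:nsm}
The constructed lattice satisfies
\[
G(L)\le G_Z(n)\big(1+O(n^{-3/2}\log^{5/2}n)\big).
\]
\end{ther}
\begin{IEEEproof}
By Theorem~\ref{thm:main}(a), $U_L(1)<1/2$, so $U_L(2^n)=0$. Therefore
\[
\int_0^\infty U_L(v)\,d(v^{2/n})\le(1-\epsilon_n)^{-2/n}\,\Gamma(1+2/n)+4n^{-10}.
\]
The claim follows from \eqref{eq:nsm}.
\end{IEEEproof}

\begin{rem}
By \cite{ZFfilter}, entropy-coded dithered quantization with this lattice and scalar pre- and post-filters compresses a memoryless Gaussian source with redundancy at most $(\log(\pi n)-2\gamma+o(1))/(2n)$ nats per sample. The NSM is within a factor $1+(2-2\gamma+o(1))/n$ of the sphere bound. Under the conjecture of \cite{CS85}, it is within $1+n^{-3/2+o(1)}$ of the best quantizer of any kind.
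\end{rem}

The algorithm in Theorem~\ref{thm:main}(c) is a trellis search, and such a search cannot be much smaller. Split $\R^n$ into orthogonal subspaces $E_1,E_2$ of dimensions $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. A trellis for $L$ with this cut has at least
\[
\Sigma=[L:(L\cap E_1)\oplus(L\cap E_2)]
\]
states there \cite{ForneyTr}. The next proposition is proved in Appendix~\ref{app:trellis}.

\begin{prop}\label{prop:trellis}
For every $C>0$ there is $c>0$ with the following property. If $n$ is large and a lattice $L\subset\R^n$ satisfies $G(L)\le G_S(n)(1+C/n)$, then $\Sigma\ge e^{c\sqrt n}$ for every such split.
\end{prop}

\section{Coding for the Unconstrained Gaussian Channel}
Let $Z\sim N(0,\sigma_z^2I_n)$, and let $P_e(L)=\Prob\{Z\notin\cV(L)\}$. Put $v_Z=\omega_n\|Z\|^n/\det L$. If the competitors of the transmitted point formed a Poisson process of the same density as $L$, the maximum-likelihood error probability would be exactly $\E[1-e^{-v_Z}]$.

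\begin{ther}\label{thm:awgn}
Uniformly in $\sigma_z$, every scaling $L$ of the constructed lattice satisfies
\begin{equation}\label{eq:pe}
P_e(L)\le\E[1-e^{-v_Z}]+O(n^{-1}\log^{7/2}n).
\end{equation}
For each fixed $\varepsilon\in(0,1)$, there is a scaling with $P_e(L)\le\varepsilon$ and
\begin{equation}\label{eq:nld}
-\frac1n\log\det L=\frac12\log\frac1{2\pi e\sigma_z^2}-\frac{Q^{-1}(\varepsilon)}{\sqrt{2n}}+\frac{\log n}{2n}+O\Big(\frac1n\Big).
\end{equation}
\end{ther}
By \cite{IZF}, the right side of \eqref{eq:nld} is the largest normalized log density of any constellation with error probability $\varepsilon$.

\begin{IEEEproof}
The vector $Z$ has the law of a uniform point in a ball of random radius $\sigma_z\sqrt W$, where $W\sim\chi^2_{n+2}$. Let $v\det L$ be the volume of this ball. As in \cite{Ord},
\[
P_e(L)=\E\Big[1-\frac{1-U_L(v)}v\Big],\qquad \E[1-e^{-v_Z}]=\E\Big[1-\frac{1-e^{-v}}v\Big].
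\]
For $v\le n^{-4}$, the first integrand is at most $n^{-2}$, by Theorem~\ref{thm:main}(b). For $v>n^{-4}$, it exceeds the second by at most $\epsilon_ne^{-v/2}+n^{-6}$, by Theorem~\ref{thm:main}(a). The variable $\log v=\frac n2\log W+\text{const}$ has density $O(n^{-1/2})$. Hence $\E[e^{-v/2};\,v>n^{-4}]=O(n^{-1/2}\log n)$, which proves \eqref{eq:pe}.

The density of $\log v_Z$ is also $O(n^{-1/2})$. Since $1-e^{-y}\le\min(1,y)$, it follows that $P_e(L)\le\Prob\{v_Z>1\}+O(n^{-1/2})$. By Stirling's formula,
\[
\log v_Z=\frac n2\log\frac{\|Z\|^2}{n\sigma_z^2}+\frac n2\log(2\pi e\sigma_z^2)-\frac12\log(\pi n)-\log\det L+o(1).
\]
The Berry-Esseen theorem for $\|Z\|^2$ now gives \eqref{eq:nld}.
\end{IEEEproof}

\section{Gaussian Gelfand-Pinsker Coding}
Consider the channel $Y=X+S+Z$ with $Z\sim N(0,\sigma_z^2I_n)$ and the power constraint $\|X\|^2\le nP$. The interference $S$ is independent of $Z$ and is known only to the encoder. It is otherwise arbitrary. The two terminals share a dither that is independent of everything else. Put
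\[
\mathsf C=\frac12\log\Big(1+\frac P{\sigma_z^2}\Big),\qquad \mathsf V=\frac{P(P+2\sigma_z^2)}{2(P+\sigma_z^2)^2}.
\]
Even for $S=0$, a code with $M$ messages and error probability $\varepsilon$ satisfies $\log M\le n\mathsf C-\sqrt{n\mathsf V}Q^{-1}(\varepsilon)+O(\log n)$ \cite{PPV}.

\begin{ther}\label{thm:gp}
For fixed $P$, $\sigma_z$ and $\varepsilon\in(0,1)$, the nested lattices of Theorem~\ref{thm:main} give a code with error probability at most $\varepsilon$ and
\[
\log M=n\mathsf C-\sqrt{n\mathsf V}\,Q^{-1}(\varepsilon)-5\log n+O(1).
\]
\end{ther}
\begin{IEEEproof}
Choose $R$ so that $nR=n\mathsf C-\sqrt{n\mathsf V}Q^{-1}(\varepsilon)-5\log n+O(1)$. Scale the pair so that $r_{L_c}(30\log n)^2=nP$. The messages are the cosets $\lambda+L_c$ with $\lambda\in L_f$, and the dither $T$ is uniform on $\cV(L_c)$. Let $\alpha=P/(P+\sigma_z^2)$.

The encoder computes $X=[\lambda-\alpha S-T]\bmod L_c$, which is uniform on $\cV(L_c)$ and independent of $Z$. If $\|X\|^2>nP$, it sends $0$ instead, and we count an error. This has probability at most $2n^{-10}$, by Theorem~\ref{thm:main}(a). The decoder quantizes $\alpha Y+T$ to $L_f$ and reduces modulo $L_c$. Modulo $L_c$,
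\[
\alpha Y+T=\lambda+W,\qquad W=\alpha Z-(1-\alpha)X .
\]
So decoding succeeds if $W\in\cV(L_f)$. Put $r=r_{L_f}(n^{-4})$.

First consider errors with $\|W\|\le r$. On the ball $\|X\|^2\le nP$, the density of $X$ is at most $30\log n$ times the uniform density. If $X$ were uniform on this ball, $W$ would have a spherically symmetric log-concave density. Its law would then be a mixture of uniform laws on centered balls. Under each of these, the event $\{\|W\|\le r,\ W\notin\cV(L_f)\}$ has probability at most $n^{-2}$, by Theorem~\ref{thm:main}(b). These errors therefore contribute at most $30n^{-2}\log n$.

Next consider $\|W\|>r$. Comparing volumes gives
\[
\frac n2\log\frac{nP}{r^2}=\log[L_f:L_c]+\log(30\log n)+4\log n .
\]
Since $P/(\alpha\sigma_z^2)=e^{2\mathsf C}$, it follows that
\[
r^2\ge n\alpha\sigma_z^2\Big(1+2\sqrt{\mathsf V/n}\,Q^{-1}(\varepsilon)+\frac{\log n}n\Big).
\]
Given $X$, the law of $\|W\|^2$ depends only on $\|X\|$ and is stochastically increasing in it. For $\|X\|^2=nP$, it is the law of $\sum_i(\alpha Z_i-(1-\alpha)\sqrt P)^2$. Each summand has mean $\alpha\sigma_z^2$ and variance $4\mathsf V(\alpha\sigma_z^2)^2$. By the Berry-Esseen theorem, these errors contribute at most $\varepsilon-\Omega(n^{-1/2}\log n)$. The total is below $\varepsilon$.
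\end{IEEEproof}

\section{Concluding Remarks}
We have derandomized the performance of random lattices in quantization and in Gaussian channel coding, including the finite-dimensional corrections. The results are asymptotic. We have not optimized the constants, and the exponent of the polynomial construction time is far too large for implementation.

Several questions remain. Our quantizer is subexponential but not polynomial, and Proposition~\ref{prop:trellis} shows that a polynomial-time quantizer of the same accuracy cannot be a full trellis search. Our lattices contain short vectors, so they are poor packings. Finally, Theorem~\ref{thm:main} concerns all but a polynomially small fraction of space, and it does not give an explicit lattice covering of polynomial density.

\appendices

\section{Proof of Lemma \ref{lem:inner}}\label{app:inner}
We build a dense lattice whose theta series is nearly a Gaussian integral, and then take the kernels of a well-chosen linear map. Implied constants depend only on $k$ and $\sigma_{\max}$.

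\emph{Step 1: the dense lattice.} Let $J=\lceil\log_4b\rceil$, and let $h_2$ be the binary entropy in bits. For $1\le j\le J$, the greedy Gilbert-Varshamov procedure finds, in time $2^{O(b)}$, a binary linear code of length $b$ and minimum distance at least $4^{-j}b$. Its $0/1$ parity-check matrix $H_j$ has at most $bh_2(4^{-j})$ rows. As in Construction D$'$ \cite{SPLAG}, let
\[
\cD=\{z\in\Z^b:\ H_jz\equiv0\pmod{2^j}\text{ for }1\le j\le J\}.
\]
Then $2^J\Z^b\subseteq\cD\subseteq\Z^b$, and $\log_2\det\cD\le b\sum_jjh_2(4^{-j})=O(b)$.

Every nonzero $z\in\cD$ has $\|z\|^2\ge b/4$. To see this, let $2^i$ be the largest power of $2$ dividing $z$. If $i\ge J$, then $\|z\|^2\ge b$. Otherwise $z/2^i$ reduces modulo $2$ to a nonzero word in the kernel of $H_{i+1}$, so it has at least $4^{-i-1}b$ odd entries.

Let $r$ be the least integer such that $s=(D\det\cD/p^{r+1})^{1/b}\le1/4$. Then $r\ge1$, $s>1/5$ and $p^r=2^{O(b)}$. Round $s$ to a rational in $[1/5,1/4]$ with $O(b)$ bits, changing $b\log s$ by at most $e^{-b}$. Put $\cM=s\cD^*$, where $\cD^*$ is the dual lattice. Thus $2^{-O(b)}\le\det\cM\le4^{-b}$, and $|\log(p^{r+1}\det\cM)-\log D|\le e^{-b}$.

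The dual $\cM^*$ has minimum distance at least $2\sqrt b$, so it has at most $(2i+1)^b$ points of norm at most $2i\sqrt b$. By Poisson summation, for every complex $u$ with $\re(1/u)\ge1$,
\begin{equation}\label{eq:poisson}
\det\cM\,(u/\pi)^{b/2}\sum_{\lambda\in\cM}e^{-u\|\lambda\|^2}=\sum_{y\in\cM^*}e^{-\pi^2\|y\|^2/u}=1+O(e^{-b}).
\end{equation}

\emph{Step 2: the chain.} For $\lambda\in\cM$, the vector $z(\lambda)=2^J\lambda/s$ is integral. The set $z(\cM)$ contains $2^J\Z^b$, so it maps onto $\F_p^b$. Let $H$ be a matrix over $\F_p$ with $r+k+1$ rows and $b$ columns. Define $\Lambda_j$ as the set of $\lambda\in\cM$ for which the first $r+j$ entries of $Hz(\lambda)$ vanish. The label of $\lambda\in\Lambda_j$ is the next entry. If $H$ has full row rank, then $\det\Lambda_j=p^{r+j}\det\cM$, so the orders and determinants are as required.

Let $C_0$ be a large constant, and let $\mathcal S$ be the set of nonzero $\lambda\in\cM$ with $\|\lambda\|^2\le C_0b$. By \eqref{eq:poisson} with $u=1$, we have $|\mathcal S|=2^{O(b)}$. Every nonzero lattice vector can be shortened by adding a Voronoi-relevant vector. Hence a breadth-first search from $0$ lists $\mathcal S$ in time $2^{O(b)}$.

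For $\lambda\in\mathcal S$, the integer $\|z(\lambda)\|^2$ is $O(b^2)$. So $\mathcal S$ is a union of $O(b^2)$ nonempty shells $\mathcal S_y=\{\lambda\in\mathcal S:\|\lambda\|^2=y\}$, and $z(\lambda)\not\equiv0\pmod p$. Two vectors of one shell that are neither equal nor opposite are linearly independent. Their images under $z$ remain independent modulo $p$, because all $2\times2$ minors are $O(b^2)$ and $p\ge b^3$.

Let $n_{j,a,y}$ be the number of vectors of $\mathcal S_y\cap\Lambda_j$ with label $a$. For uniformly random $H$, it follows that $n_{j,a,y}$ has mean $\mu_{j,y}=|\mathcal S_y|p^{-(r+j+1)}$ and variance at most $2\mu_{j,y}$. Define
\[
\Psi(H)=\sum_{j=0}^k\sum_{a\in\F_p}\sum_y\frac{(n_{j,a,y}-\mu_{j,y})^2}{\mu_{j,y}}+p^2\,\#\{w\ne0:\ wH=0\}.
\]
The last term has mean at most $p^{r+k+3-b}\le1$, so $\E\Psi=O(pb^2)$.

After expansion, $\Psi$ is a rational combination of $2^{O(b)}$ indicators of linear systems in the entries of $H$. Its expectation given some of the entries can therefore be computed exactly by Gaussian elimination. Fixing the entries one at a time, by the method of conditional expectations \cite{AS}, yields in time $2^{O(b)}$ a matrix with $\Psi(H)=O(pb^2)<p^2$. This matrix has full row rank.

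\emph{Step 3: flatness.} Fix $j,a,\sigma,\zeta$, and put $u=\zeta/\sigma^2$ and $D'=\det\Lambda_{j+1}$. We compare the sum in Definition~\ref{def:flat} with
\[
p^{-(r+j+1)}\sum_{\lambda\in\cM}e^{-u\|\lambda\|^2},
\]
after multiplying both by $D'(u/\pi)^{b/2}$. By \eqref{eq:poisson}, the second then equals $1+O(e^{-b})$, and its term $\lambda=0$ has modulus at most $e^{-b}$.

In either sum, the vectors with $\|\lambda\|^2>C_0b$ contribute at most
\[
D'|u/\pi|^{b/2}e^{-C_0b\re u/2}\sum_{\lambda\in\cM}e^{-\re u\,\|\lambda\|^2/2}\le2^{O(b)}e^{-C_0b\re u/2}.
\]
Here the constant in $O(b)$ does not depend on $C_0$, so the bound is at most $e^{-b}$ for $C_0$ large.

The remaining difference comes from $\mathcal S$. By the Cauchy-Schwarz inequality and \eqref{eq:poisson} at $2\re u$, it is at most
\[
D'\Big|\frac u\pi\Big|^{b/2}\Psi^{1/2}\Big(\sum_y\mu_{j,y}e^{-2y\re u}\Big)^{1/2}
\le(2\Psi)^{1/2}\Big(\frac{D'^{\,2/b}|u|^2}{2\pi\re u}\Big)^{b/4}.
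\]
We have $|\zeta|^2/\re\zeta\le0.282$. By \eqref{eq:detcond}, the expression in the last bracket is at most $0.282\,e^{46/45}<e^{-0.24}$. Also $\Psi^{1/2}=O(b\,e^{b/100})$. The total error is therefore $O(b\,e^{-b/20})\le e^{-b/25}$. \hfill$\blacksquare$

\section{Proof of Proposition \ref{prop:pairs}}\label{app:pairs}
\emph{Part 1.} Group the vectors of $L^\circ$ by their codeword of labels. For each codeword, the sum factors over the blocks. By flatness, the $i$th factor is $(\pi/\zeta)^{b_i/2}D_i^{-1}(1+O(e^{-b/25}))$, whatever the label is. Now use $|\cC|/\prod_iD_i=1/\det L$ and $Ne^{-b/25}\le n^{-K}$.

\emph{Part 2.} By \eqref{eq:p}, $h\ge\theta b/32$ and $hm\ge(\theta C_b/16)\sqrt{n\log n}$. For $C_b$ large, \eqref{eq:chi} shows that each of the at most $n^2$ conditions defining $\cT$ fails with probability at most $n^{-K-2}$.

\emph{Part 3.} Fix $A\subset[N]$ with $A\ne\emptyset,[N]$, and let $B=[N]\setminus A$. Write $d=d(A)$ and $c=c(A)$, so that $d+c\ge1$. We count the pairs whose difference $\lambda$ is nonzero exactly on the blocks in $A$. By \eqref{eq:mean}, their expected number is
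\[
\Pi_A=\frac1{\det L}\sum_\lambda\vol\{x:\ x\in\cT_0,\ x+\lambda\in\cT_0\}.
\]
Let $f$ denote the standard Gaussian density in any dimension. On $\cT_0$ we have $f(x)\ge n^{-K}(2\pi e)^{-n/2}$. So every $x$ counted above satisfies
\begin{equation}\label{eq:one}
1\le n^{2K}(2\pi e)^n\,f(x_B)^2\,f(x_A)\,f(x_A+\lambda_A).
\end{equation}
The union of the low sections is empty, or all of $[N]$, or a union of $c$ cyclic intervals. The set $B$ differs from it in $d$ positions. Hence $x\in\cT_0$ implies $\|x_B\|^2\ge b_B-h(d+mc)-2K\log n$, and so
\[
f(x_B)\le(2\pi e)^{-b_B/2}\,n^K\,p^{(d+mc)/64}.
\]
Apply this to one factor $f(x_B)$ in \eqref{eq:one}, and integrate the remaining factors over all $x$. The integral is $\prod_{i\in A}(4\pi)^{-b_i/2}e^{-\|\lambda_i\|^2/4}$.

The labels of $\lambda$ form a codeword of $\cC_A$. By flatness at $\zeta=\frac14$, the sum of these products over $\lambda$ is at most $2|\cC_A|/\prod_{i\in A}D_i$. Moreover $|\sum_{i\in A}\eta_i|=O(d+c)$. Using \eqref{eq:Di}, \eqref{eq:det} and Lemma~\ref{lem:outer}, we obtain
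\[
\Pi_A\le3n^{3K}e^{O(d+c)}\,p^{(d+mc)/64}\,p^{\dim\cC_A-|A|/2}\le n^{3K}p^{-(d+c)/32}.
\]
At most $2\ell^{2c}N^d\le2n^{2(d+c)}$ sets $A$ have given values of $d$ and $c$. Therefore
\[
\sum_A\Pi_A\le2n^{3K}\sum_{i\ge1}(i+1)\big(n^2p^{-1/32}\big)^i\le n^{-K},
\]
provided $p\ge n^{32(4K+3)}$. This holds for $C_b$ large. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:main}}\label{app:main}
Set $\tau=10^6\log n$ and $K=10^6+40$, and choose $C_b$ according to Proposition~\ref{prop:pairs}.

\subsection{Running times}
Both $p$ and $2^{O(b)}$ are polynomial in $n$. The lattice $L_j$ in \eqref{eq:L} is generated by $\prod_i\Lambda_{j+1}^{(i)}$ and lifts of a basis of $\cC$, so a basis is found in polynomial time.

To quantize a vector, first compute for every block and every label the closest point in the corresponding coset, using \cite{MV}. It remains to find the codeword of $\cC$ with the least total squared distance. For each of the $p^{m/2}$ values of $u_1$, run the Viterbi algorithm over $\ell$ sections with $p^m$ branches each. Since $m\log p=O(\sqrt{n\log n})$, this proves (c).

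\subsection{First and second moments}
Properties (a) and (b) are scale invariant, so we use the normalization \eqref{eq:det}. By \eqref{eq:mean}, the expected number of points of $\cP$ with level at most $s$ is
\[
v(s)=v(0)\,(1+2s/n)_+^{n/2},\qquad v(0)=(\pi n)^{-1/2}(1+o(1)).
\]
We always have $v(s)\le v(0)e^s$, and $v(s)\ge v(0)e^s(1-O(n^{-1}\log^2n))$ for $|s|=O(\log n)$. Also, $U_L(v(s))$ is the probability that $\cP$ has no point of level at most $s$.

For $\re z=\re z'=1$, let
\[
F(z)=\E\sum_{x\in\cP}e^{-zt(x)},\qquad F(z,z')=\E\sum_{x\in\cP}\sum_{\lambda\in L^\circ}e^{-zt(x)-z't(x+\lambda)}.
\]
Gaussian integration in \eqref{eq:mean} gives
\begin{equation}\label{eq:F}
F(z)=\frac{e^{zn/2}}{\det L}\Big(\frac{2\pi}z\Big)^{n/2},\qquad
F(z,z')=\frac{e^{(z+z')n/2}}{\det L}\Big(\frac{2\pi}{z+z'}\Big)^{n/2}\sum_{\lambda\in L^\circ}e^{-\zeta\|\lambda\|^2},
\end{equation}
where $\zeta=zz'/(2(z+z'))$. If $|z-1|$ and $|z'-1|$ are at most $1/50$, then $|\zeta-\frac14|\le\frac1{100}$. In that case Proposition~\ref{prop:pairs}(1) gives
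\begin{equation}\label{eq:factor}
F(z,z')=F(z)F(z')\big(1+O(n^{-K})\big).
\end{equation}
For all $z,z'$ with real part $1$, we have $|F(z)|\le F(1)\le2$ and $|F(z,z')|\le F(1,1)\le2$. Proposition~\ref{prop:pairs}(2) and the bound on $F(1)$ also give
\begin{equation}\label{eq:atyp}
\E\sum_{x\in\cP\setminus\cT}e^{-t(x)}\le2n^{-K},\qquad \E\,\#\{x\in\cP:\ t(x)<-K\log n\}\le2n^{-K}.
\end{equation}

We can now prove (b). By monotonicity, it suffices to treat $v=n^{-4}$. Let $v(s)=v$, so that $s<0$ and $e^s\le4\sqrt n\,v$. Let $Y$ be the number of points of $\cP\cap\cT_0$ with level at most $s$. By \eqref{eq:atyp}, $\E Y\ge v-4n^{-K}$. By Proposition~\ref{prop:pairs}(3),
\[
\E Y(Y-1)\le e^{2s}F(1,1)+n^{-K}\le32nv^2+n^{-K}.
\]
Hence $1-U_L(v)\ge\E Y-\E Y(Y-1)\ge(1-n^{-2})v$.

\subsection{Two lemmas}
Put $\rho=(48K\log n/n)^{1/2}$ and $\tau'=(1-2\rho)\tau$.

\begin{lem}\label{lem:angle}
With probability at least $1-3n^{-K}$, all distinct $x,x'\in\cP\cap\cT_0$ satisfy $\langle x,x'\rangle\le\rho n$.
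\end{lem}
\begin{IEEEproof}
By Proposition~\ref{prop:pairs}(3), we need only consider pairs with $\lambda=x'-x\in L^\circ$. A violating pair has $\|\lambda\|^2\le2n+4K\log n-2\rho n\le(2-\rho)n$. Put $y=\rho/8$. For such a pair,
\[
1\le n^{2K}e^{-t(x)-t(x')}e^{y((2-\rho)n-\|\lambda\|^2)}.
\]
Sum over all pairs as in \eqref{eq:F}, and use Proposition~\ref{prop:pairs}(1) with $\zeta=\frac14+y$. The expected number of violating pairs is at most
\[
2n^{2K}e^{y(2-\rho)n}(1+4y)^{-n/2}\le2n^{2K}e^{-y\rho n+4y^2n}=2n^{2K}e^{-\rho^2n/16}=2n^{-K}.
\]
\end{IEEEproof}

For real $s$, let $q_s(t)=\Phi((s-t)/\sqrt{\tau'})$, and define
\[
Z_s=\sum_{x\in\cP\cap\cT_0}q_s(t(x)),\qquad \bar Z_s=\E\sum_{x\in\cP}q_s(t(x)).
\]

\begin{lem}\label{lem:conc}
If $\mu=e^{s+\tau'/2}\le3n$, then $\E|Z_s-\bar Z_s|\le n^{-13}$.
\end{lem}
\begin{IEEEproof}
The Chernoff bound gives $q_s(t)\le e^{a(s-t)+a^2\tau'/2}$ for all $a\ge0$. Taking $a=1,2,\frac12$, we get
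\[
q_s(t)\le\mu e^{-t},\qquad q_s(t)\le\mu^2e^{\tau}e^{-2t},\qquad q_s(t)^2\le\mu e^{-\tau'/4}e^{-t}.
\]
The first bound gives $\bar Z_s\le6n$. We use \eqref{eq:atyp} for the points outside $\cT$ or below level $-K\log n$, and the second bound for the points above level $K\log n$. This gives
\[
0\le\bar Z_s-\E Z_s\le O(\mu n^{-K}+n^{-K}+\mu^2e^\tau n^{-K})\le n^{-30}.
\]

We split $\E Z_s^2$ into three parts. The diagonal terms contribute at most $2\mu e^{-\tau'/4}$, by the third bound. Pairs of distinct points with difference outside $L^\circ$ contribute at most $n^{-K}$. For the pairs with difference in $L^\circ$, we drop the restriction to $\cT_0$ and use Laplace inversion:
\[
q_s(t)=\int_{\R}\psi(y)e^{-zt}\,dy,\qquad z=1+\mathrm iy,\qquad \psi(y)=\frac{e^{zs+\tau'z^2/2}}{2\pi z}.
\]
Note that $|\psi(y)|\le\mu e^{-\tau'y^2/2}$. These pairs contribute at most $\iint\psi(y)\psi(y')F(z,z')\,dy\,dy'$, whereas
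\[
\bar Z_s^2=\iint\psi(y)\psi(y')F(z)F(z')\,dy\,dy'.
\]
On the square $|y|,|y'|\le1/50$, we apply \eqref{eq:factor}. Outside it, $F(z,z')$ and $F(z)F(z')$ are bounded. So the two integrals differ by $O(\mu^2n^{-K}+\mu^2e^{-\tau'/5000})$.

Altogether $\E Z_s^2\le\bar Z_s^2+n^{-30}$. Hence $\E(Z_s-\bar Z_s)^2\le n^{-30}+2\bar Z_sn^{-30}\le n^{-26}$.
\end{IEEEproof}

\subsection{Proof of (a)}
We show that, for $n^{-10}\le v\le30\log n$,
\begin{equation}\label{eq:goal}
U_L(v)\le e^{-(1-\epsilon_n)v}+n^{-11}.
\end{equation}
This suffices. For smaller $v$, the right side of (a) is at least $1$. For larger $v$, we have $U_L(v)\le U_L(30\log n)\le n^{-20}+n^{-11}\le n^{-10}$.

Let $v(s_0)=v$, so that $-10\log n\le s_0\le\log n$. Let $W\sim N(0,(\tau/n)I_n)$ be independent of $X$. The set $\cP+W$ has the same law as $\cP$, and
\[
t(x+W)=t(x)+\langle x,W\rangle+\|W\|^2/2 .
\]
Thus $U_L(v)$ is the probability that this quantity exceeds $s_0$ for all $x\in\cP$. By \eqref{eq:chi}, we have $\|W\|^2\le\tau(1+\rho)$ except with probability $n^{-12}$.

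For $x\in\cP\cap\cT_0$, put $Y_x=\sqrt n\,\langle x,W\rangle/\|x\|$. For these points, $\sqrt n/\|x\|=1+O(n^{-1}\log n)$ and $t(x)=O(\log n)$. So, with $s_1=s_0-\tau/2-\rho\tau$,
\begin{equation}\label{eq:void}
U_L(v)\le\Prob\{Y_x>s_1-t(x)\text{ for all }x\in\cP\cap\cT_0\}+n^{-12}.
\end{equation}

Condition on a value of $X$ for which the conclusion of Lemma~\ref{lem:angle} holds. Then $(Y_x)$ is a finite centered Gaussian vector, with variances $\tau$ and covariances at most $2\rho\tau$. By Slepian's inequality, the conditional probability in \eqref{eq:void} does not decrease if we replace $Y_x$ by $\xi+\sqrt{\tau'}\,\xi_x$. Here $\xi\sim N(0,2\rho\tau)$ and the $\xi_x\sim N(0,1)$ are independent. After this replacement, the probability equals
\[
\E_\xi\prod_{x\in\cP\cap\cT_0}\big(1-q_{s_1-\xi}(t(x))\big)\le\E_\xi\,e^{-Z_{s_1-\xi}}.
\]
We have $\Prob\{|\xi|>1\}\le n^{-12}$. For $|\xi|\le1$ and $s=s_1-\xi$,
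\[
s+\tau'/2=s_0-2\rho\tau-\xi\le1+\log n ,
\]
so Lemma~\ref{lem:conc} applies. Since $e^{-y}$ is $1$-Lipschitz on $[0,\infty)$, averaging over $X$ gives
\begin{equation}\label{eq:almost}
U_L(v)\le\E_\xi\big[e^{-\bar Z_{s_1-\xi}};\ |\xi|\le1\big]+n^{-11}.
\end{equation}

It remains to bound $\bar Z_s$ from below. By its definition, $\bar Z_s=\E\,v(s+\xi')$ with $\xi'\sim N(0,\tau')$. Also $\E[e^{\xi'};\,|\xi'|\le2\tau]\ge e^{\tau'/2}(1-2e^{-\tau/2})$. Using the bounds on $v(\cdot)$, including $v(0)e^{s_0}\ge v$, we find
\[
\bar Z_{s_1-\xi}\ge v(0)\,e^{s_0-2\rho\tau-\xi}\big(1-O(n^{-1}\log^2n)\big)\ge v'e^{-\xi}\ge v'(1-\xi),
\]
where $v'=(1-3\rho\tau)v$. The expectation in \eqref{eq:almost} is therefore at most
\[
\E\,e^{-v'(1-\xi)}=\exp(-v'+\rho\tau v'^2).
\]
As $v'\le30\log n$, this proves \eqref{eq:goal} with $\epsilon_n=\rho\tau(3+30\log n)=O(n^{-1/2}\log^{5/2}n)$. \hfill$\blacksquare$

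\section{Proof of Proposition \ref{prop:trellis}}\label{app:trellis}
Let $Y=\omega_n\|X\|^n/\det L$, with $X$ uniform on $\cV(L)$. The hypothesis gives $\E Y^{2/n}\le1+C/n$, so $\E\log Y\le C/2$ by Jensen's inequality. Since $\Prob\{Y\le y\}\le y$, we have $\E(-\log Y)_+\le1$. Hence $\E(\log Y)_+\le C/2+1$. By Markov's inequality, $1-U_L(v)\ge1/2$ for $v=e^{C+2}$.

We may assume that $\Sigma$ is finite. Let $n_i=\dim E_i$ and $\Delta_i=\det(L\cap E_i)$, so that $\Delta_1\Delta_2=\Sigma\det L$. Let $\mathcal B$ be the centered ball of radius $r=r_L(v)$. Define $r_1,r_2>0$ by
\[
\Delta_2\,\omega_{n_1}r_1^{n_1}=\Delta_1\,\omega_{n_2}r_2^{n_2}=n^{-1/2}\vol\mathcal B .
\]
If $x=(x_1,x_2)\in\cV(L)$, then $x_i\in\cV(L\cap E_i)$ for $i=1,2$. So the points of $\cV(L)$ with $\|x_1\|\le r_1$ or $\|x_2\|\le r_2$ have total volume at most $2n^{-1/2}\vol\mathcal B$.

If $\cV(L)\cap\mathcal B$ has any other points, they satisfy $r_1<\|x_1\|<r_1'$, where $r_1'=(r^2-r_2^2)^{1/2}$. The product of the balls of radii $r_1'$ and $r_2$ lies in $\mathcal B$. Comparing its volume with the product of the two equations above gives $(r_1'/r_1)^{n_1}\le n\Sigma/v\le n\Sigma$.

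For $x$ uniform on $\mathcal B$, the ratio $\|x_1\|^2/r^2$ has the beta distribution with parameters $n_1/2$ and $n_2/2+1$. Its density is $O(\sqrt n)$, and so is the density of its logarithm. Therefore
\[
\frac1{2v}\le\frac{1-U_L(v)}v\le\frac2{\sqrt n}+O(\sqrt n)\,\frac{\log(n\Sigma)}{n_1}.
\]
This gives $\log\Sigma=\Omega(\sqrt n)$, with a constant that depends only on $C$. \hfill$\blacksquare$

\end{document}
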